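\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ms}{\mathscr{M}}
\newcommand{\Kc}{\mathsf{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\glob}{\mathrm{glob}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[The maximal operator in nonpositive curvature]{On the Hardy--Littlewood maximal operator in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Maximal operator, nonpositive curvature, contracting element, weak type $(1,1)$}
\subjclass[2020]{42B25, 43A85, 53C20, 20F65}

\begin{document}
\begin{abstract}
Let $M$ be the universal cover of a closed Riemannian manifold of nonpositive sectional curvature. We prove that the centred Hardy--Littlewood maximal operator on $M$ is of weak type $(1,1)$. The same is shown for right-angled Artin groups and Coxeter groups with their standard word metrics. The assumption on the curvature cannot be omitted.
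\end{abstract}
\maketitle

\section{Introduction}
On a metric measure space $(X,d,\mu)$, the centred Hardy--Littlewood maximal operator is
\[
\Ms f(x)=\sup_{r>0}\frac{1}{\mu(B(x,r))}\int_{B(x,r)}|f|\,d\mu .
\]
If $\mu$ is doubling, a covering argument shows that $\Ms$ is of weak type $(1,1)$. This argument breaks down when balls grow exponentially. The endpoint results available in that case rest either on the structure of a transitive Lie group or on some form of hyperbolicity. The universal cover of a closed manifold of nonpositive curvature has in general neither.

On symmetric spaces of the noncompact type, Clerc and Stein~\cite{CS} proved that $\Ms$ is bounded on $L^p$ for $p>1$, and Str\"omberg~\cite{Str} proved the weak type $(1,1)$. For Damek--Ricci spaces and homogeneous trees, see~\cite{ADY} and~\cite{NT}. Pinched negative curvature alone does not give the weak type $(1,1)$, and the range of $p$ then depends on the pinching; see~\cite{Str,Loh,MPSV}. A theorem of Chalmoukis, Meda, Papageorgiou and Santagati~\cite{CMPS} gives the weak type $(1,1)$ on Gromov hyperbolic spaces of purely exponential volume growth. This covers the universal covers of closed manifolds of strictly negative curvature.

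Fujiwara and Nevo~\cite{FN} proved the weak type $(1,1)$ on nonelementary word hyperbolic groups. For several classes of groups which contain flats, among them right-angled Artin groups and Coxeter groups, they obtained a weak type inequality on $L(\log L)^c$. These works leave open the endpoint estimate on spaces which contain flats and are not symmetric. Our main result settles it for manifolds with a compact quotient.

\begin{theorem}\label{thm:main}
Let $M$ be the universal cover of a closed Riemannian manifold of nonpositive sectional curvature, with its Riemannian distance and measure. Then $\Ms$ is bounded from $L^1(M)$ to $L^{1,\infty}(M)$.
\end{theorem}

By interpolation, $\Ms$ is bounded on $L^p(M)$ for all $p>1$. We are not aware of an earlier proof of this for any finite $p$, for instance when $M$ covers a nonpositively curved graph manifold. Theorem~\ref{thm:main} contains Str\"omberg's theorem, which is not used in the proof. There is also a discrete counterpart, in which the term \emph{contracting} has the meaning recalled in Section~\ref{sec:spaces}.

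\begin{theorem}\label{thm:groups}
Let $\Gamma=\Gamma_0\times\Gamma_1\times\dots\times\Gamma_k$ carry the counting measure and the word metric defined by the union of finite generating sets of the factors. Assume that $\Gamma_0$ is virtually nilpotent, and that each $\Gamma_i$ with $i\geq1$ is not virtually cyclic and has an element which is contracting in its Cayley graph. Then $\Ms$ is bounded from $\ell^1(\Gamma)$ to $\ell^{1,\infty}(\Gamma)$.
\end{theorem}

A right-angled Artin group or a finitely generated Coxeter group is the product of its irreducible factors. Each of these is virtually abelian or has a contracting element in its standard Cayley graph~\cite{CG}. For these groups, Theorem~\ref{thm:groups} thus removes the logarithms from the inequality of~\cite{FN}. It applies also to nonelementary relatively hyperbolic groups with any word metric; see the examples in~\cite{Yang}. Our method does not reach arbitrary cocompact CAT(0) spaces, because it uses rank rigidity.

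The starting point is an idea from the work of Bruno and Sj\"ogren~\cite{BS} on the Riesz transforms for the inverse Gauss measure. They split the operator into a local and a global part. In the critical case of order two, they reduce the global part to a kernel of the form $e^{-t}t^{-(D-1)/2}$ on paraboloids $|w|\lesssim\sqrt t$ in $\R\times\R^{D-1}$; see~\cite[Lemma 4.4]{BS}, which relies on~\cite[Proposition 8]{LS}. In~\cite[Lemma 4.3]{BS}, they control a level set one ray at a time, by its extreme point on the ray, and then integrate over the directions.

The same kernel majorizes the global part of $\Ms$ when $(t,w)$ records the distances in the de Rham factors of $M$. We write it as an average of kernels carried by single parabolas. On each parabola, the role of the extreme point is taken by a selection of disjoint shadows, in the spirit of the covering argument in~\cite{Str}. This yields a maximum principle, which turns an $L^2$ estimate into the weak type $(1,1)$. Such a use of a maximum principle is classical in potential theory, see~\cite{QV}, and $L^2$ estimates were the basis of~\cite{NT} and~\cite{FN}. The geometric input comes from rank rigidity and from Yang's work~\cite{Yang} on contracting elements.

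Section~\ref{sec:spaces} describes the factors of $M$ and isolates three properties that they share. The local part of $\Ms$ is treated in Section~\ref{sec:local}. In Section~\ref{sec:lemmata} we verify the three properties and derive a criterion for the weak type $(1,1)$. It is applied to the global part in Section~\ref{sec:global}. Finally, Section~\ref{sec:sol} shows that Theorem~\ref{thm:main} fails without the curvature assumption.

\smallskip
All balls are closed. For $s\in\R^\ell$ we put $|s|_1=\sum_i|s_i|$. The letters $c$ and $C$ stand for positive constants which depend only on the space, and the symbols $\lesssim$, $\gtrsim$ and $\approx$ indicate estimates valid up to such constants. Every measure on a space under consideration is called $\mu$.

\section{The spaces and their maximal operators}\label{sec:spaces}
We write $\Ms_\loc$ and $\Ms_\glob$ for the operators obtained by restricting the supremum in $\Ms$ to $r\le1$ and to $r>1$, respectively.

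Let $Y$ be a proper geodesic space with a base point $o$. Suppose that a group $\Gamma$, not virtually cyclic, acts on $Y$ properly and cocompactly by isometries. Suppose also that $\Gamma$ preserves a Radon measure $\mu$ with $\mu(B(y,1))\approx1$. For a closed set $A$, let $\pi_A(x)$ be the set of points of $A$ nearest to $x$. The set $A$ is \emph{contracting} if there is a $C_0>0$ such that
\[
\operatorname{diam}\pi_A(\gamma)\le C_0
\]
for every geodesic segment $\gamma$ at distance at least $C_0$ from $A$. An element $f\in\Gamma$ is \emph{contracting} if $j\mapsto f^jo$ is a quasi-isometric embedding of $\mathbb Z$ with contracting image. If $\Gamma$ has such an element, we call $Y$ a \emph{rank one space}. A Cayley graph is regarded here as a metric graph, with the counting measure on its vertices.

We need two facts about rank one spaces from~\cite[Theorem B and Section 2]{Yang}. First, there is an $h>0$ such that
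\begin{equation}\label{eq:growth}
\mu(B(y,r))\approx e^{hr},\qquad y\in Y,\ r\ge1;
\end{equation}
for manifolds this is due to Knieper~\cite{Kn}. Second, there are infinitely many contracting elements $f_i$ which are \emph{independent}. This means that for every $r$, the $r$-neighbourhoods of any two of the orbits $\langle f_i\rangle o$ have bounded intersection.

Now let $M$ be as in Theorem~\ref{thm:main}, with de Rham decomposition
\begin{equation}\label{eq:deRham}
M=\R^n\times Y_1\times\dots\times Y_k .
\end{equation}
Then \emph{each $Y_i$ is a symmetric space of the noncompact type or a rank one space}. Indeed, a subgroup of finite index of the deck group preserves the factors. Its projection to the isometry group of $Y_i$ is cocompact and satisfies the duality condition. If $Y_i$ is not symmetric, this projection is discrete by~\cite[Proposition 4.1]{Eb}, and $Y_i$ has geometric rank one by the rank rigidity theorem of Ballmann and Burns--Spatzier~\cite[Theorem C]{Ba}. The projection then contains an axial isometry whose axis bounds no flat half-plane~\cite[Chapter III]{Ba}, and such an isometry is contracting~\cite[Theorem 5.4]{BF}. The projection is not virtually cyclic, since $Y_i$ has at least quadratic volume growth.

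The two kinds of factors will be treated together. Let $(Y,\mu)$ be a $\sigma$-finite measure space and let $\sigma\colon Y\times Y\to[0,\infty)^\ell$ be measurable. Assume that $\varrho=|\sigma|_1$ is symmetric. We call $\sigma$ a \emph{shadow structure} if the following hold, with constants independent of $y$, $s$ and $T$.
\begin{itemize}
\item[(S1)] For $y\in Y$ and $s\in[0,\infty)^\ell$, the measure of $\{z\colon|\sigma(y,z)-s|_1\le r\}$ is at most $C_re^{|s|_1}$ for every $r$, and at least $c\,e^{|s|_1}$ for some fixed $r=R_0$.
\item[(S2)] For some $\varepsilon\in(0,1)$, the operator with kernel $e^{-(1-\varepsilon)\varrho}$ is bounded on $L^2(Y)$.
\item[(S3)] Given $y\in Y$ and $T>0$, there are a probability space $(\Omega,P)$ and events $O(z)$, defined when $\varrho(y,z)\le T$, such that $P(O(z))\gtrsim e^{-\varrho(y,z)}$ and
\[
O(x)\cap O(z)\ne\emptyset\quad\Longrightarrow\quad\varrho(x,z)\le|\sigma(y,z)-\sigma(y,x)|_1+C .
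\]
\end{itemize}
One should think of $O(z)$ as the shadow cast by $z$ when the light source is at $y$. If $Y_1,\dots,Y_k$ have shadow structures $\sigma^1,\dots,\sigma^k$, then $(\sigma^1,\dots,\sigma^k)$ is one on their product. To see this, take products of the sets in (S1), of the operators in (S2) and of the probability spaces in (S3).

Theorem~\ref{thm:main} is the combination of Proposition~\ref{prop:local} (the local part) and Proposition~\ref{prop:global} (the global part). Theorem~\ref{thm:groups} is proved at the end of Section~\ref{sec:global}.

\section{The local part of the maximal operator}\label{sec:local}
The curvature plays no role at small scales.
\begin{proposition}\label{prop:local}
If $M$ is as in Theorem~\ref{thm:main}, then $\Ms_\loc$ is of weak type $(1,1)$.
\end{proposition}
\begin{proof}
Since $M$ has a compact quotient, $\mu(B(x,r))\approx r^{\dim M}$ for $x\in M$ and $0<r\le5$. The set $\{\Ms_\loc f>\lambda\}$ is covered by balls of radius at most $1$ on which the mean of $|f|$ exceeds $\lambda$. There is a disjoint subfamily whose fivefold enlargements still cover this set. Its measure is therefore at most $C\|f\|_1/\lambda$.
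\end{proof}
The same argument, applied to all radii, gives both theorems when $k=0$, because $\R^n$ and virtually nilpotent groups are doubling. From now on $k\ge1$.

\section{Some technical lemmata}\label{sec:lemmata}
We start with a selection principle that will be used twice.

\begin{lemma}\label{lem:select}
Let $Q$ be a set and $\tau\colon Q\to[0,T]$ a function. Let $O(z)$, $z\in Q$, be subsets of a finite measure space whose measures have a positive lower bound. Then there is a finite set $A\subseteq Q$ such that the sets $O(x)$, $x\in A$, are pairwise disjoint, and for every $z\in Q$ some $x\in A$ satisfies
\[
O(x)\cap O(z)\neq\emptyset\qquad\text{and}\qquad\tau(x)\le\tau(z)+1 .
\]
\end{lemma}
\begin{proof}
For $j=0,1,2,\dots$ in turn, keep adding to $A$ points with $j\le\tau<j+1$ whose sets are disjoint from all those already chosen, until no such point remains. The lower bound on the measures makes the procedure finite.
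\end{proof}

\begin{lemma}\label{lem:sym}
A symmetric space $Y=G/\Kc$ of the noncompact type has a shadow structure.
\end{lemma}
\begin{proof}
Let $o$ be the point fixed by $\Kc$. Fix a Cartan subspace, positive roots $\alpha$ with multiplicities $m_\alpha$, and simple roots $\alpha_1,\dots,\alpha_\ell$. Write
\[
2\rho=\sum_{\alpha>0}m_\alpha\alpha=\sum_{i=1}^\ell b_i\alpha_i,\qquad b_i>0 .
\]
For $y,z\in Y$ there is a unique $H=H(y,z)$ in the closed positive chamber such that $(y,z)=(go,ge^Ho)$ for some $g\in G$. It is Lipschitz in each variable, and $d(y,z)=|H|$. We define $\sigma_i=b_i\alpha_i(H)$, so that $\varrho=2\rho(H)$. For any $H,H'$ in the Cartan subspace,
\begin{equation}\label{eq:flat}
\varrho(e^Ho,e^{H'}o)=\sum_{\alpha>0}m_\alpha|\alpha(H'-H)|\le\sum_{i=1}^\ell b_i|\alpha_i(H'-H)| .
\end{equation}
In particular, $\varrho$ is symmetric.

In polar coordinates, $\mu$ has density $c\prod_{\alpha>0}(\sinh\alpha(H))^{m_\alpha}$. This is at most $Ce^{2\rho(H)}$, and comparable to $e^{2\rho(H)}$ when all $\alpha_i(H)\geq1$. Thus (S1) holds.

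By Herz's principle~\cite{Herz}, the $L^2$ operator norm of a nonnegative radial kernel is its integral against the spherical function $\varphi_0$. One has $\varphi_0(e^H)\lesssim(1+|H|)^{C}e^{-\rho(H)}$, see~\cite[Section 4.6]{GV}. This gives (S2) for any $\varepsilon<1/2$.

For (S3) we may take $y=o$. Let $\Omega=\Kc$ with its Haar probability measure, and put
\[
O(z)=\{\kappa\in\Kc\colon d(\kappa e^Ho,z)\le2\},\qquad H=H(o,z).
\]
The function $w\mapsto P\{\kappa\colon d(\kappa e^Ho,w)\le1\}$ has integral $\mu(B(o,1))$. By (S1), it vanishes outside a set of measure at most $Ce^{2\rho(H)}$. Hence it is at least $ce^{-2\rho(H)}$ at some $w$. The corresponding set of $\kappa$ lies in a left translate of $O(z)$, so $P(O(z))\gtrsim e^{-\varrho(o,z)}$. If $\kappa\in O(x)\cap O(z)$, then $x$ and $z$ are within distance $2$ of $\kappa e^{H(o,x)}o$ and $\kappa e^{H(o,z)}o$, respectively. The implication in (S3) now follows from~\eqref{eq:flat}.
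\end{proof}

The next lemma is a version of the extension lemma of~\cite{Yang}, with two light sources instead of one.

\begin{lemma}\label{lem:ext}
Let $Y$ be a rank one space. There is an $R\geq1$ with the following property. For all $x,y,p\in Y$ and $s\ge0$, there is a compact set $O\subseteq B(p,s+R)$ with $\mu(O)\gtrsim e^{hs}$ such that every geodesic from $x$ or $y$ to a point of $O$ meets $B(p,R)$.
\end{lemma}
\begin{proof}
By cocompactness we may assume $p=o$. Take independent contracting elements $f_1,\dots,f_4$. Let $A_i=\langle f_i\rangle o$ and $\pi_i=\pi_{A_i}$, and let $C_0$ be a common contraction constant. The definition has two consequences.
\begin{itemize}
\item[(a)] If $q\in\pi_i(w)$, $q'\in\pi_i(w')$ and $d(q,q')>C_0$, then every geodesic from $w$ to $w'$ meets both $B(q,2C_0)$ and $B(q',2C_0)$.
\item[(b)] A geodesic with endpoints within $2C_0$ of $A_i$ stays within $7C_0$ of $A_i$.
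\end{itemize}
For (a), consider the first and the last point of the geodesic within $C_0$ of $A_i$. For (b), note that each excursion out of the $2C_0$-neighbourhood of $A_i$ has length at most $5C_0$.

Call the index $i$ \emph{good} for $w$ if $\pi_i(w)$ meets $B(o,L)$, where $L$ is a large constant. Suppose that $i$ is not good for $w$. By (a) and (b), any geodesic from $o$ to $w$ stays within $7C_0$ of $A_i$ for a length $L-2C_0$. By independence, we can thus fix $L$ so that for each $w$ at most one index fails to be good.

At least two indices are then good for both $x$ and $y$, and every $w$ has one of these two as a good index. So for one of them, say $i$, the compact set
\[
W=\{w\in B(o,s+1)\colon i\text{ is good for }w\}
\]
satisfies $\mu(W)\gtrsim e^{hs}$, by~\eqref{eq:growth}. Fix $N$ with $d(o,f_j^No)>2L+C_0$ for $j=1,\dots,4$, and put $O=f_i^NW$. For $z\in O$, the set $\pi_i(z)$ meets $B(f_i^No,L)$. By (a), every geodesic from $x$ or $y$ to $z$ meets $B(o,L+2C_0)$.
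\end{proof}

\begin{lemma}\label{lem:rankone}
If $Y$ is a rank one space, then $\sigma=hd$ is a shadow structure with $\ell=1$.
\end{lemma}
\begin{proof}
Property (S1) follows from~\eqref{eq:growth}.

\smallskip
\emph{Step 1.} We prove (S3). Fix $x,y\in Y$ and $r\ge1$. For $p\in B(y,r)$, let $O(p)$ be the set given by Lemma~\ref{lem:ext} with $s=r-d(y,p)$. Then
\begin{equation}\label{eq:O}
O(p)\subseteq B(y,r+R),\qquad\mu(O(p))\gtrsim e^{h(r-d(y,p))}.
\end{equation}
If $O(p)$ meets $O(q)$, then $p$ and $q$ lie within $R$ of one geodesic starting at $y$. Therefore
\begin{equation}\label{eq:aligned}
d(p,q)\le|d(y,p)-d(y,q)|+4R .
\end{equation}
This gives (S3), if we take $r\ge T/h$ and let $\Omega$ be $B(y,r+R)$ with the normalized measure.

\smallskip
\emph{Step 2.} Let $(x|z)_y=\frac12\big(d(y,x)+d(y,z)-d(x,z)\big)$. We claim that for $b>0$
\begin{equation}\label{eq:horoball}
\mu(E_b)\lesssim e^{hr}/b,\qquad\text{where}\quad E_b=\{z\in B(y,r)\colon(x|z)_y\ge b\}.
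\end{equation}
Let $z\in O(p)$. Both $d(y,p)+d(p,z)-d(y,z)$ and $d(x,p)+d(p,z)-d(x,z)$ lie in $[0,2R]$, and so
\begin{equation}\label{eq:gromov}
|(x|z)_y-(x|p)_y|\le R .
\end{equation}
For $0\le a\le b$, apply Lemma~\ref{lem:select} to $Q=\{p\in B(y,r)\colon(x|p)_y=a\}$, with $\tau=d(y,\cdot)$. Let $A$ be the resulting set.

If $z\in E_b$, a geodesic from $y$ to $z$ contains a point $q\in Q$, by continuity. Choose $p\in A$ such that $O(p)$ meets $O(q)$ and $d(y,p)\le d(y,q)+1$. By~\eqref{eq:aligned},
\[
d(p,z)\le d(p,q)+r-d(y,q)\le r-d(y,p)+4R+2 .
\]
Hence~\eqref{eq:growth}, \eqref{eq:O} and~\eqref{eq:gromov} imply
\[
\mu(E_b)\lesssim\sum_{p\in A}e^{h(r-d(y,p))}\lesssim\mu\Big(\bigcup_{p\in A}O(p)\Big)\le\mu\{z\in B(y,r+R)\colon|(x|z)_y-a|\le R\}.
\]
The sets on the right are disjoint as $a$ runs through the multiples of $3R$ in $[0,b]$. Summing over these $a$, we obtain~\eqref{eq:horoball}.

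\smallskip
\emph{Step 3.} We prove (S2). Let $S_r$ be the operator with kernel $\one_{\{d(y,z)\le r\}}$. If $d(y,z)\ge r/2$ and $d(o,z)\le d(o,y)$, then $(o|z)_y\ge r/4$. The kernel of $S_r$ is thus at most
\[
\one_{\{d(y,z)\le r/2\}}+J(y,z)+J(z,y),\qquad J(y,z)=\one_{\{d(y,z)\le r,\ (o|z)_y\ge r/4\}} .
\]
The integral of $J$ in $z$ is at most $Ce^{hr}/r$ by~\eqref{eq:horoball}, and its integral in $y$ is at most $Ce^{hr}$. Schur's test gives $\|S_r\|_{2\to2}\lesssim r^{-1/2}e^{hr}$ for $r\geq2$.

If $d(y,z)\le jr$, divide a geodesic from $y$ to $z$ into $j$ equal parts, and consider the unit balls centred at the division points. This shows that the kernel of $S_{r+2}^{\,j}$ is at least $c^{j-1}$ at $(y,z)$. Consequently
\[
\|S_{jr}\|_{2\to2}\le\big(Cr^{-1/2}e^{hr}\big)^j\le2^{-j}e^{hjr},\qquad j\ge1,
\]
for a sufficiently large $r$, which we now fix. Since $e^{-(1-\varepsilon)hd}\lesssim\sum_{j\ge1}e^{-(1-\varepsilon)hjr}\one_{\{d\le jr\}}$, property (S2) holds as soon as $e^{\varepsilon hr}<2$.
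\end{proof}

In the rest of this section, $Y$ is any space with a shadow structure and $X=\R^n\times Y$, where $n\ge0$. We write the points of $X$ as $x=(x_0,x')$, and set
\[
u(y,z)=\big(z_0-y_0,\ \sigma(y',z')\big)\in\R^n\times\R^\ell,\qquad t(y,z)=\varrho(y',z').
\]
Fix a norm $\|\cdot\|$ on $\R^n\times\R^\ell$. A curve $\gamma=(v,s)\colon[t_0,\infty)\to\R^n\times\R^\ell$ is \emph{admissible} if $v$ is $1$-Lipschitz, each $s_i$ is nondecreasing, and $\sum_is_i(\tau)=\tau$ for all $\tau\geq t_0$. With such a curve we associate the kernel
\[
K_\gamma(y,z)=e^{-t}\,\one_{\{t\ge t_0,\ \|u-\gamma(t)\|\le1\}},\qquad u=u(y,z),\quad t=t(y,z).
\]
We also need the kernel
\[
\widetilde K(x,z)=e^{-(1-\varepsilon)\varrho(x',z')-\varepsilon|z_0-x_0|},
\]
which by (S2) defines a bounded operator $\widetilde T$ on $L^2(X)$. The following maximum principle is the central estimate.

\begin{lemma}\label{lem:max}
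For every admissible curve $\gamma$, every measurable set $E\subseteq X$ and every $y\in X$,
\[
\int_EK_\gamma(y,z)\,d\mu(z)\le C\sup_{x\in E}\int_E\widetilde K(x,z)\,d\mu(z),
\]
where $C$ is independent of $\gamma$, $E$ and $y$.
\end{lemma}
\begin{proof}
Write $\tau(z)=t(y,z)$. For $T>0$, let $Q$ be the set of $z\in E$ with $K_\gamma(y,z)>0$ and $\tau(z)\le T$. Attach to each $z\in Q$ the event $O(z')$ given by (S3) for the point $y'$. Let $A\subseteq Q$ be as in Lemma~\ref{lem:select}.

Given $z\in Q$, choose $x\in A$ such that $O(x')$ meets $O(z')$ and $\Delta:=\tau(z)-\tau(x)\ge-1$. The coordinates of $s$ are monotone, so
\[
|s(\tau(z))-s(\tau(x))|_1=|\Delta|\le\Delta+2 .
\]
The points $u(y,z)$ and $u(y,x)$ are within distance $1$ of $\gamma(\tau(z))$ and $\gamma(\tau(x))$, respectively. Thus (S3) and the Lipschitz condition on $v$ give
\[
\varrho(x',z')\le\Delta+C\qquad\text{and}\qquad|z_0-x_0|\le\Delta+C .
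\]
It follows that $e^{-\Delta}\lesssim\widetilde K(x,z)$, and hence
\[
K_\gamma(y,z)=e^{-\tau(x)}e^{-\Delta}\lesssim P(O(x'))\,\widetilde K(x,z).
\]
We conclude that $K_\gamma(y,z)\lesssim\sum_{x\in A}P(O(x'))\widetilde K(x,z)$ for all $z\in Q$. The events in this sum are disjoint, so their probabilities add up to at most $1$. Now integrate over $Q$ and let $T\to\infty$.
\end{proof}

\begin{lemma}\label{lem:weak}
Let $(\gamma_\xi)$ be a measurable family of admissible curves, and $\nu$ a finite measure on its set of parameters. Suppose that
\[
0\le K\le K_0+\int K_{\gamma_\xi}\,d\nu(\xi),\qquad\text{where}\quad\sup_y\int K_0(y,z)\,d\mu(z)<\infty .
\]
Then the operator $Tf(z)=\int K(y,z)f(y)\,d\mu(y)$ is of weak type $(1,1)$.
\end{lemma}
\begin{proof}
Let $f\ge0$, and let $F$ be a subset of $\{Tf>\lambda\}$ of finite measure. Put $N=\|\widetilde T\|_{2\to2}$. Since $\int_F\widetilde T\one_F\,d\mu\le N\mu(F)$, the set
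\[
E=\Big\{x\in F\colon\int_F\widetilde K(x,z)\,d\mu(z)\le2N\Big\}
\]
satisfies $\mu(E)\ge\mu(F)/2$. It does not depend on $\xi$. Lemma~\ref{lem:max} therefore shows that $\int_EK(y,z)\,d\mu(z)\le C$ for every $y\in X$. Thus
\[
\lambda\,\mu(F)\le2\int_ETf\,d\mu\le C\|f\|_1 .\qedhere
\]
\end{proof}

\section{The global part of the maximal operator}\label{sec:global}
\begin{proposition}\label{prop:global}
If $M$ is as in Theorem~\ref{thm:main}, then $\Ms_\glob$ is of weak type $(1,1)$.
\end{proposition}
\begin{proof}
By~\eqref{eq:deRham} and Lemmata~\ref{lem:sym} and~\ref{lem:rankone}, $M=\R^n\times Y$, where $Y$ has a shadow structure of some dimension $\ell\ge1$. The construction of $\sigma$ shows that
\[
d(y,z)=\|u(y,z)\|
\]
for a Euclidean norm $\|\cdot\|$ on $\R^n\times\R^\ell$ which extends the norm of $\R^n$ and makes the two factors orthogonal. Let $D=n+\ell$, and let $W$ be the kernel of the linear form $(v,s)\mapsto\sum_is_i$. Let $\eta$ be the vector orthogonal to $W$ on which this form equals $1$.

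The component of $\eta$ in $\R^n$ vanishes, and its $\ell$ remaining coordinates are positive. For a rank one factor this is clear, and for a symmetric factor it holds because $\langle\rho,\alpha_i\rangle>0$. After multiplying the metric by a constant, we may assume that $\|\eta\|=1$. Then
\[
u=t\eta+w,\qquad w\in W,\qquad\|u\|^2=t^2+\|w\|^2,
\]
where $u=u(y,z)$ and $t=t(y,z)$. Fix $a\in(0,1]$ so small that the last $\ell$ coordinates are positive on the ball of radius $a$ about $\eta$.

\smallskip
\emph{Step 1.} We majorize $\Ms_\glob$ by an integral operator. Let $C_1$ be a large constant, and let $r$ be large. Consider the points
\[
(v,s)=(r-C_1)\eta+w,\qquad w\in W,\quad\|w\|\le\sqrt r .
\]
They have $s\in[0,\infty)^\ell$ and norm at most $r-C_1+1$. For each of them, the set
\[
\{z\colon|z_0-y_0-v|\le1,\ |\sigma(y',z')-s|_1\le R_0\}
\]
lies in $B(y,r)$, and by (S1) its measure is at least $ce^r$. Among these sets there are at least $cr^{(D-1)/2}$ disjoint ones. Hence $\mu(B(y,r))\gtrsim(1+r)^{(D-1)/2}e^r$. By cocompactness, this extends to all $r\ge1$. It follows that
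\[
\Ms_\glob f(z)\lesssim\int K(y,z)|f(y)|\,d\mu(y),\qquad K(y,z)=(1+\|u\|)^{-\frac{D-1}2}e^{-\|u\|}.
\]
We verify the assumption of Lemma~\ref{lem:weak} for a constant multiple of $K$.

\smallskip
\emph{Step 2.} Let $K_0$ be the restriction of $K$ to the region where $t<1$ or $\|w\|>at$. In this region $\|u\|\ge t+c\|u\|-1$, so that $K_0\lesssim e^{-t-c\|u\|}$. Divide the range of $u$ into unit cubes and apply (S1) to each cube. This gives $\sup_y\int K_0(y,z)\,d\mu(z)<\infty$.

\smallskip
\emph{Step 3.} Assume now that $t\ge1$ and $\|w\|\le at$. Then $\|u\|-t=\|w\|^2/(\|u\|+t)\ge\|w\|^2/(3t)$, and so
\begin{equation}\label{eq:parabolic}
K(y,z)\le e^{-t}\,t^{-\frac{D-1}2}\,e^{-\frac{\|w\|^2}{3t}} .
\end{equation}
For $\xi\in W$, consider the parabola
\[
\gamma_\xi(\tau)=\tau\eta+\sqrt\tau\,\xi,\qquad\tau\ge t_\xi:=\max\big(1,\|\xi\|^2/(4a^2)\big).
\]
It satisfies $\|\gamma_\xi'(\tau)-\eta\|\le a$, and is therefore admissible. Let $d\nu(\xi)=e^{-\|\xi\|^2/6}\,d\xi$ on $W$.

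The points $\xi$ with $\|\sqrt t\,\xi-w\|\le a$ form a ball of volume comparable to $t^{-(D-1)/2}$. For these $\xi$ we have $\|\xi\|\le2a\sqrt t$, so $t\ge t_\xi$ and $K_{\gamma_\xi}(y,z)=e^{-t}$. We also have $\|\xi\|^2\le2\|w\|^2/t+2$. The right-hand side of~\eqref{eq:parabolic} is thus at most $C\int K_{\gamma_\xi}(y,z)\,d\nu(\xi)$. Lemma~\ref{lem:weak} ends the proof.
\end{proof}

For word metrics, the parabolas are replaced by rays.

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
For $i\geq1$, the Cayley graph of $\Gamma_i$ is a rank one space. Let $h$ be the largest of the corresponding exponents in~\eqref{eq:growth}. Write $\Gamma=Y\times Z$, where $Y$ is the product of the $\ell$ factors whose exponent equals $h$. The remaining factors grow more slowly, so
\begin{equation}\label{eq:Z}
\sum_{\zeta\in Z}e^{-hd(1,\zeta)}<\infty .
\end{equation}
By Lemma~\ref{lem:rankone}, $Y$ has a shadow structure with $\varrho=hd$. Applying (S1) at well separated points $s$ with $|s|_1=hr-R_0$, we see that balls of radius $r\ge0$ in $Y$, and hence in $\Gamma$, have measure at least $c(1+r)^{\ell-1}e^{hr}$. Therefore
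\[
\Ms f(z,\zeta)\lesssim\sum_{y\in Y}K(y,z)\,g(y,\zeta),\qquad K=(1+\varrho)^{1-\ell}e^{-\varrho},
\]
where $g(y,\zeta)=\sum_{\zeta_1\in Z}e^{-hd(\zeta,\zeta_1)}|f(y,\zeta_1)|$. By~\eqref{eq:Z}, $\|g\|_1\lesssim\|f\|_1$. It is thus enough to prove that $K$ defines an operator of weak type $(1,1)$ on $Y$, and then sum over $\zeta$.

Let $\nu$ be the uniform probability measure on the simplex $\{\xi\in[0,\infty)^\ell\colon|\xi|_1=1\}$. The rays $\gamma_\xi(\tau)=\tau\xi$, $\tau\ge0$, are admissible curves with $n=0$. If $s\in[0,\infty)^\ell$ and $t=|s|_1$, then $\nu\{\xi\colon\|t\xi-s\|\le1\}\gtrsim(1+t)^{1-\ell}$. Hence $K\lesssim\int K_{\gamma_\xi}\,d\nu(\xi)$, and Lemma~\ref{lem:weak} applies.
\end{proof}

\section{Unboundedness without the curvature assumption}\label{sec:sol}
Let $\mathrm{Sol}$ be $\R^3$ with the metric $e^{-2z}dx^2+e^{2z}dy^2+dz^2$. It is homogeneous, its Riemannian measure is $dx\,dy\,dz$, and it is the universal cover of certain torus bundles over the circle.

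\begin{proposition}\label{prop:sol}
On $\mathrm{Sol}$, the operator $\Ms$ is not of weak type $(p,p)$ for any $p<\infty$.
\end{proposition}
\begin{proof}
We first verify that
\begin{equation}\label{eq:solvol}
\mu(B(0,r))\lesssim e^r ;
\end{equation}
compare~\cite{Sch}. Join the origin to a point $(x,y,z)$ by a unit speed path of length at most $r$. Let $[-b,a]$ be the range of the third coordinate along the path. The total variation of this coordinate is at least $2(a+b)-|z|$, so
\[
q:=r+|z|-2(a+b)\ge0 .
\]
The variation outside any horizontal slab of thickness $1$ is at least $2(a+b-1)-|z|$. The path therefore spends a time at most $q+2$ in such a slab. Summing over slabs, we get $|x|\lesssim(q+2)e^a$ and $|y|\lesssim(q+2)e^b$.

Fix $z$, and round $a$ and $b$ up to integers. Since $a\ge\max(z,0)$ and $b\ge\max(-z,0)$, each value of their sum arises from at most $C(r-|z|+1)$ pairs. Also, $e^{a+b}=e^{(r+|z|-q)/2}$. The section of $B(0,r)$ at height $z$ thus has area at most $C(r-|z|+1)e^{(r+|z|)/2}$. Integration over $|z|\le r$ gives~\eqref{eq:solvol}.

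For large $L$, let $f$ be the characteristic function of the box
\[
Q=\{|x|\le2e^L,\ |y|\le2,\ L\le z\le L+1\},
\]
so that $\|f\|_p^p\approx e^L$. Let $(x,y,z)$ belong to the tube $J=\{|x|\le e^L,\ |y|\le1,\ 0\le z\le L\}$. The set
\[
\{(x',y',z')\colon|x'-x|\le e^L,\ |y'-y|\le e^{-z},\ L\le z'\le L+1\}
\]
is contained in $Q$ and has measure $4e^{L-z}$. Each of its points can be reached from $(x,y,z)$ by a path of length at most $L-z+3$, which changes first $y$, then $z$ and finally $x$. By~\eqref{eq:solvol} and homogeneity, $\Ms f\gtrsim1$ on $J$. But $\mu(J)=4Le^L\approx L\|f\|_p^p$, and $L$ is arbitrarily large.
\end{proof}

\end{document}
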